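\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\n}{\mathcal{N}}
\newcommand{\aut}{{\rm Aut}(\p)}
\newcommand{\act}{{\rm Act}}
\newcommand{\fix}{{\rm Fix}}
\newcommand{\id}{{\rm id}}
\newcommand{\pr}{{\rm pr}}
\def\acts{\curvearrowright}

\begin{document}

\title[Compact groups and the pseudo-arc]{Comeager orbits, compact groups, and the pseudo-arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact metrizable group has an action on the pseudo-arc whose conjugacy class is comeager. For a profinite group, this class consists exactly of the actions that fix one point and are free elsewhere. We also classify all actions of finite groups on the pseudo-arc up to conjugacy. This answers questions of Anderson and Brechner. For the projective Fra\"{i}ss\'{e} limit $\p$ associated with the pseudo-arc, we prove that the involutions without fixed points form one conjugacy class, which is open and dense among all involutions.
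\end{abstract}

\maketitle

\section{Introduction}

\subsection{The pseudo-arc}

A {\em continuum} is a nonempty compact connected metric space. It is {\em hereditarily indecomposable} if any two of its subcontinua that intersect are nested. It is {\em chainable} if it has continuous maps to $[0,1]$ with arbitrarily small fibers. By Bing \cite{B2}, up to homeomorphism just one nondegenerate continuum has both properties. This is the {\em pseudo-arc} $P$.

Each nondegenerate subcontinuum $K$ of $P$ is again a pseudo-arc. It is partitioned into uncountably many dense {\em composants}. Every proper subcontinuum of $K$ lies in one composant, and every finite subset of a composant lies in a continuum inside that composant.

We fix a metric $d$ on $P$, and we write $d$ also for the supremum metric on the homeomorphism group $H(P)$. We will use the following known results.

\smallskip

(P1) (Bing \cite{B1}, Lehner \cite{Leh}) A homeomorphism between two proper subcontinua of $P$, which may be points, extends to an element of $H(P)$.

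(P2) (Irwin--Solecki \cite{IS}) If $p,q\colon P\to[0,1]$ are continuous surjections and $\eta>0$, then $|p\circ g-q|<\eta$ for some $g\in H(P)$.

(P3) (Fugate--McLean \cite{FM}) The set of common fixed points of a compact group of homeomorphisms of a tree-like continuum is a continuum, and in particular is nonempty. This applies to all subcontinua of $P$.

(P4) (Lewis \cite{L3}) The group $H(P)$ contains no nondegenerate continuum.

\subsection{The pseudo-arc and its projective Fra\"{i}ss\'{e} limit}

Let $\g$ be the family of graphs $[n]=\{1,\ldots,n\}$, where $i$ and $j$ are joined by an edge when $|i-j|\leq 1$. Irwin and Solecki \cite{IS} constructed the projective Fra\"{i}ss\'{e} limit $\p$ of $\g$. It is a Cantor set with a closed edge relation. This relation is an equivalence relation with classes of size at most two, and the quotient is $P$. We write $\pi\colon\p\to P$ for the quotient map.

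By connectedness, the {\em epimorphisms} from $\p$, or from a member of $\g$, onto a member of $\g$ are just the continuous surjections that preserve edges. Say that $q$ {\em refines} $\phi$ if $\phi=\psi q$ for some map $\psi$. We need three properties of $\p$.

\smallskip

(L1) Each continuous map from $\p$ to a finite set is refined by an epimorphism onto a member of $\g$.

(L2) For epimorphisms $\phi_1,\phi_2\colon\p\to A$ there is $g\in\aut$ with $\phi_1g=\phi_2$.

(L3) For epimorphisms $\phi\colon\p\to A$ and $\psi\colon B\to A$ there is an epimorphism $q\colon\p\to B$ with $\psi q=\phi$.

\smallskip

The automorphism group $\aut$ carries the topology of uniform convergence. The subgroups $V_\phi=\{g\colon \phi g=\phi\}$, for epimorphisms $\phi$, form a basis at the identity. Each automorphism induces a homeomorphism of $P$, denoted by the same letter. This defines a continuous injective homomorphism $\aut\to H(P)$.

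\subsection{Results}

Let $I(\p)$ and $I(P)$ be the sets of solutions of $f^2=\id$ in $\aut$ and in $H(P)$. Kwiatkowska \cite{K} proved that the conjugacy action $\aut\acts I(\p)$ has a comeager orbit and that $H(P)\acts I(P)$ has a dense orbit. Later Bice and Malicki \cite{BM} found a dense conjugacy class in $H(P)$, and Po\'or and Solecki \cite{PS} found a dense diagonal conjugacy class in $H(P)^{\mathbb N}$. We obtain comeager orbits for $H(P)$ itself, we replace $\mathbb{Z}/2$ by an arbitrary compact metrizable group, and we say exactly what the orbits are.

All compact groups below, including profinite ones, are metrizable. For a compact group $\Gamma$, let $\act(\Gamma)$ be the space of continuous actions $\alpha\colon\gamma\mapsto\alpha_\gamma$ of $\Gamma$ on $P$. It is a Polish space with the metric $d(\alpha,\beta)=\max_\gamma d(\alpha_\gamma,\beta_\gamma)$, and $H(P)$ acts on it continuously by conjugation. Thus $\act(\mathbb{Z}/2)=I(P)$. An action is {\em free off a point} if it fixes a point and all other points have trivial stabilizers.

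\begin{theorem}\label{main}
For every compact group $\Gamma$, the action $H(P)\acts\act(\Gamma)$ has a comeager orbit. If $\Gamma$ is profinite, this orbit is the set of all actions that are free off a point.
\end{theorem}

Theorem \ref{main} comes with a classification, which covers all actions of finite groups. Let $\n(\alpha)$ be the set of subgroups of $\Gamma$ that occur as the stabilizer of more than one point.

\begin{theorem}\label{class}
Let $\Gamma$ be profinite. The map $\alpha\mapsto\n(\alpha)$ induces a bijection from the conjugacy classes of actions of $\Gamma$ on $P$ with finitely many distinct stabilizers onto the nonempty finite chains of closed normal subgroups of $\Gamma$.
\end{theorem}

For a periodic $h\in H(P)$, let $D(h)$ be the set of numbers that occur as the least period of more than one point.

\begin{corollary}\label{cor}
\begin{enumerate}
\item A compact group acts faithfully on $P$ if and only if it is profinite. In particular, every finite group embeds in $H(P)$.
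\item Periodic $h,h'\in H(P)$ are conjugate if and only if $D(h)=D(h')$. The sets $D(h)$ are exactly the nonempty finite sets of positive integers that are linearly ordered by divisibility.
\item Every periodic homeomorphism of $P$ has roots of all orders.
\end{enumerate}
\end{corollary}

Corollary \ref{cor} settles three problems on the pseudo-arc recorded in \cite{Pe}. Anderson asked whether every Cantor group acts faithfully on $P$. Brechner asked for the conjugacy classification of periodic homeomorphisms, and whether each of them has a square root.

The closest earlier results are due to Lewis and Toledo. Lewis constructed homeomorphisms of $P$ of every finite order \cite{L1} and faithful actions of inverse limits of finite solvable groups \cite{L2}. Toledo showed that every subcontinuum is the fixed set of a periodic homeomorphism (see \cite{Pe}). In \cite{T} he approached conjugacy by representing two periodic homeomorphisms with the same multiplicity structure on parallel inverse sequences of graphs. We claim no novelty for the existence of the actions of cyclic groups.

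Our last theorem sharpens the main theorem of \cite{K}. It also shows that, for larger compact groups, passing from $\p$ to $P$ cannot be avoided.

\begin{theorem}\label{pre}
\begin{enumerate}
\item The involutions without fixed points in $\p$ form a single orbit of $\aut\acts I(\p)$. This orbit is open and dense.
\item Every compact subgroup of $\aut$ has at most two elements.
\end{enumerate}
\end{theorem}

By (2), no periodic homeomorphism of $P$ of order at least three is conjugate to an element of $\aut$. The first homeomorphism with no conjugate in $\aut$ was constructed in \cite{PS}.

\begin{remark}
We do not decide whether the whole group $H(P)$, or $\aut$, has a comeager conjugacy class; see \cite{M} for recent work on problems of this kind.
\end{remark}

Theorems \ref{main} and \ref{class} and Corollary \ref{cor} are proved in Section 2, except for the construction of the actions, which is in Section 3. Section 4 is devoted to Theorem \ref{pre}. Appendix A contains a Baire category criterion and the mountain climbing lemmas that we use.

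\section{Orbits in $H(P)\acts\act(\Gamma)$}

In this section $\Gamma$ is profinite, unless we say otherwise. We first describe the stabilizers of an action.

\begin{lemma}\label{struct}
Let $\alpha\in\act(\Gamma)$ fix a point $e$, and let $K\subseteq P$ be a continuum.
\begin{enumerate}
\item If $\alpha_\gamma K$ meets $K$, then $\alpha_\gamma K=K$. In particular, $K$ is invariant if $e\in K$.
\item If $\alpha_\gamma K=K$ and $e\notin K$, then $\alpha_\gamma$ fixes $K$ pointwise.
\item The stabilizers of points are normal and linearly ordered by inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two continua are nested. Replacing $\gamma$ by $\gamma^{-1}$ if needed, assume that $\alpha_\gamma K\subseteq K$. Then $\alpha_{\gamma^n}K\subseteq\alpha_\gamma K$ for all $n\geq 1$. Since $\gamma^{n!}\to 1$, we get $K\subseteq\alpha_\gamma K$.

(2) Apply (P3) to the closed subgroup generated by $\gamma$, acting on $K$ and on $P$. The fixed set of $\alpha_\gamma$ is a continuum that meets $K$ and contains $e$. As $e\notin K$, it contains $K$.

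(3) Let $K_x$ be the least continuum containing $e$ and $x$. By (P3), the stabilizer of $x$ is the pointwise stabilizer of $K_x$. The continua $K_x$ are invariant and nested.
\end{proof}

A {\em flag} of length $k\geq1$ is a sequence $F$ of continua
\[
\{e\}=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_k=P.
\]
Let $\n=\{N_1\supsetneq\dots\supsetneq N_k\}$ be a chain of closed normal subgroups of $\Gamma$; we allow $N_1=\Gamma$. Let $X(F,\n)$ be the set of actions that fix $e$ and for which every point of $F_i\setminus F_{i-1}$ has stabilizer $N_i$, for $i=1,\ldots,k$. Each $F_i\setminus F_{i-1}$ is infinite, so $\n(\alpha)=\n$ for all $\alpha\in X(F,\n)$.

Every action with finitely many stabilizers belongs to some $X(F,\n)$. Indeed, take a fixed point $e$ by (P3), list the stabilizers of the points other than $e$ as $N_1\supsetneq\dots\supsetneq N_k$, and let $F_i=\fix(N_i)$.

Theorems \ref{main} and \ref{class} will follow from two propositions. We write $d_H$ for the Hausdorff metric.

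\begin{proposition}\label{exist}
For every nonempty finite chain $\n$ of closed normal subgroups of $\Gamma$ there is a flag $F$ with $X(F,\n)\neq\emptyset$.
\end{proposition}

\begin{proposition}\label{approx}
Let $\alpha\in X(F,\n)$ and $\beta\in\act(\Gamma)$, and suppose that $\alpha_\gamma x=x$ always implies $\beta_\gamma x=x$. Then for every $\delta>0$ there is $g\in H(P)$ such that
\[
d(g\alpha g^{-1},\beta)\leq\delta,\qquad d(g,\id)\leq d(\alpha,\beta)+\delta,
\]
and $d_H(gF_i,F_i)\leq\delta$ for all $i$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{class}]
The map is constant on conjugacy classes, and it is onto by Proposition \ref{exist}. By (P1), applied successively inside $F_1,F_2,\ldots,F_k$, the group $H(P)$ acts transitively on flags of length $k$. So it suffices to show that the closed subgroup $G=\{g\colon gF_i=F_i\text{ for all }i\}$ acts transitively on $X=X(F,\n)$.

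The set $X$ is a $G_\delta$ in $\act(\Gamma)$. Indeed, it is defined by the closed conditions that $\Gamma$ fixes $e$ and $N_i$ fixes $F_i$ pointwise, together with the conditions that $\alpha_\gamma x\neq x$ on the $\sigma$-compact sets $(\Gamma\setminus N_i)\times(P\setminus F_{i-1})$.

Let $\alpha,\beta\in X$, and let $g_n$ be given by Proposition \ref{approx} for $\delta=1/n$. The flags of length $k$ form a locally closed subset of a power of the hyperspace of $P$, and hence a Polish space. Effros' theorem \cite{E} says that the orbit maps of a continuous transitive action of a Polish group on a Polish space are open. Since $g_nF\to F$, there are $f_n\to\id$ with $h_n=f_ng_n\in G$. Then
\[
h_n\alpha h_n^{-1}\to\beta\qquad\text{and}\qquad\limsup_n d(h_n,\id)\leq d(\alpha,\beta).
\]
Thus every $G$-orbit is dense in $X$. Moreover, for each $r>0$ the conjugates of $\alpha$ by those $g\in G$ with $d(g,\id)<r$ are dense in the open $r$-ball around $\alpha$ in $X$. Lemma \ref{baire} shows that $X$ is one orbit.
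\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (P4), the identity component of a compact group acts trivially in every action on $P$. Dividing by it, we may assume that $\Gamma$ is profinite. By Theorem \ref{class}, applied to the chain consisting of the trivial subgroup, the actions that are free off a point exist and form one orbit.

By (P3), this orbit is the set of actions in which no $\gamma\neq1$ fixes two distinct points. The triples $(\gamma,x,y)$ with $\gamma\neq 1$ and $x\neq y$ form a $\sigma$-compact set, so the orbit is a $G_\delta$.

To see that it is dense, take any $\beta\in\act(\Gamma)$ and a point $e$ fixed by $\beta$. By (P1), some $\alpha$ in the orbit fixes $e$. Proposition \ref{approx} shows that $\beta$ is a limit of conjugates of $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) follows from Theorem \ref{main} and (P4). Part (2) is Theorem \ref{class} for finite cyclic groups. For (3), given $h$ and $m\geq 1$, use (2) to find a periodic $g$ with $D(g)=\{mn\colon n\in D(h)\}$. Then $D(g^m)=D(h)$, so $h$ is conjugate to $g^m$.
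\end{proof}

We now turn to Proposition \ref{approx}. As in arguments with Rokhlin towers, we take the identity map on an approximate fundamental domain of $\alpha$ and spread it out using $\beta$. The pieces of this domain come from the next lemma.

\begin{lemma}\label{slice}
Let $\alpha\in\act(\Gamma)$, let $C\subseteq P$ be closed and invariant, and let $L$ be a component of $C$. Let $H$ be an open subgroup containing $\{\gamma\colon\alpha_\gamma L=L\}$, and let $U\supseteq L$ be open. Then there is a set $W$ with $L\subseteq W\subseteq C\cap U$ such that $S=\bigcup_{h\in H}\alpha_hW$ is clopen in $C$ and $\alpha_\gamma S\cap S=\emptyset$ for all $\gamma\notin H$.
\end{lemma}

\begin{proof}
Write $L$ as the intersection of a decreasing sequence of clopen subsets $W_n$ of $C$ contained in $U$. Suppose that for each $n$ there is $\gamma_n\notin H$ such that $\alpha_{\gamma_n}W_n$ meets $W_n$. For a limit point $\gamma\notin H$ of $(\gamma_n)$, the component $\alpha_\gamma L$ meets $L$ and so equals $L$. This is impossible. Hence some $W=W_n$ is disjoint from $\alpha_\gamma W$ for all $\gamma\notin H$, and then so is $S$ from $\alpha_\gamma S$. The set $S$ is open in $C$, and it is compact because $H$ and $W$ are.
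\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
We use the compatible $\beta$-invariant metric
\[
\rho(x,y)=\max_\gamma d(\beta_\gamma x,\beta_\gamma y)\geq d(x,y).
\]
By chainability, choose a continuous surjection $p\colon P\to[0,1]$ and $0<\eta<1/2$, and then $0<\epsilon\leq\delta/4$, so that
\begin{align*}
|p(x)-p(y)|\leq3\eta&\implies\rho(x,y)\leq\delta/4,\\
\rho(x,y)\leq\epsilon&\implies|p(x)-p(y)|\leq\eta.
\end{align*}
For $1\leq i\leq k$, a composant of $F_i$ that misses $F_{i-1}$ contains a continuum $L_i$ that is $\epsilon$-dense in $F_i$ with respect to $\rho$. Let $O$ be an $\alpha$-invariant open neighborhood of $e$ that misses all $L_i$ and lies in the $\rho$-ball of radius $\epsilon$ around $e$. Put $C=P\setminus O$ and $\Delta(x,\gamma)=\rho(\alpha_\gamma x,\beta_\gamma x)$.

\smallskip
\noindent{\bf Claim.} There are clopen subsets $S_1,\ldots,S_m$ of $C$, with $m\geq k$, and open subgroups $H_1,\ldots,H_m$ such that:
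\begin{enumerate}
\item[(a)] $S_j$ is $H_j$-invariant under $\alpha$, and the sets $\alpha_\gamma S_j$, for $j\leq m$ and $\gamma H_j\in\Gamma/H_j$, partition $C$;
\item[(b)] $\Delta\leq 2\epsilon$ on $S_j\times H_j$;
\item[(c)] $L_i\subseteq S_i$ for $i\leq k$.
\end{enumerate}

\begin{proof}[Proof of the Claim]
Let $L$ be a component of $C$ with setwise stabilizer $N$ under $\alpha$. By Lemma \ref{struct}(2) and the assumption on $\beta$, the function $\Delta$ vanishes on $L\times N$. Hence $\Delta\leq\epsilon$ on $U\times H$ for some open set $U\supseteq L$ and some open subgroup $H\supseteq N$. Take $S$ from Lemma \ref{slice}. It satisfies (b), because
\[
\Delta(\alpha_{h'}x,h)\leq\Delta(x,hh')+\Delta(x,h').
\]
The saturation $\bigcup_\gamma\alpha_\gamma S$ is an invariant clopen subset of $C$.

The components containing $L_1,\ldots,L_k$ have the distinct normal stabilizers $N_1,\ldots,N_k$, so they lie in distinct orbits. Taking their sets $U$ small, we make the corresponding $k$ saturations pairwise disjoint. List these first, and add finitely many others to cover $C$. Finally, remove from each $S$ the saturations of its predecessors.
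\end{proof}

For each $j$ fix a set $R_j\ni 1$ of representatives of the left cosets of $H_j$. Define $\xi\colon P\to P$ by $\xi(x)=e$ for $x\in O$, and
\[
\xi(\alpha_ty)=\beta_ty\qquad\text{for }y\in S_j,\ t\in R_j.
\]
The restriction of $\xi$ to $C$ is continuous, $\xi$ is the identity on each $L_i$, and $d(\xi(x),x)\leq d(\alpha,\beta)+\epsilon$ for all $x$. By Lemma \ref{struct}(1), each $F_i$ is invariant under both actions, so $L_i\subseteq\xi(F_i)\subseteq F_i$ for $i\geq1$. Moreover,
\begin{equation}\label{equiv}
\rho(\xi(\alpha_\gamma x),\beta_\gamma\xi(x))\leq2\epsilon\qquad\text{for all }\gamma\text{ and }x.
\end{equation}
Indeed, for $x\in O$ both points equal $e$. For $x=\alpha_ty$ as above, write $\gamma t=t'h$ with $t'\in R_j$ and $h\in H_j$. The two points are then $\beta_{t'}\alpha_hy$ and $\beta_{t'}\beta_hy$, and their distance is $\Delta(y,h)$.

It remains to approximate $\xi$ by a homeomorphism. If $x=\alpha_ty$ lies on the boundary of $O$, then so does $y$, and $\rho(\xi(x),e)=\rho(y,e)\leq\epsilon$. So on this boundary $p\xi$ is within $\eta$ of $p(e)$. By Tietze's theorem there is a continuous $q\colon P\to[0,1]$ that equals $p\xi$ on $C$ and satisfies $|q-p\xi|\leq\eta$ everywhere.

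Since $q=p$ on $L_k$, which is $\epsilon$-dense in $P$, the range of $q$ contains $[\eta,1-\eta]$. After an affine rescaling, which changes $q$ by at most $\eta$, it is onto. Now (P2) gives $g\in H(P)$ with $|pg-p\xi|\leq3\eta$, and therefore $\rho(g(x),\xi(x))\leq\delta/4$ for all $x$. By \eqref{equiv},
\[
\rho(g\alpha_\gamma x,\beta_\gamma gx)\leq\delta/4+2\epsilon+\delta/4\leq\delta.
\]
The other two inequalities follow from the properties of $\xi$ listed above.
\end{proof}

\section{Actions with prescribed stabilizers}

In this section we prove Proposition \ref{exist}. Like Lewis \cite{L1,L2}, we work with inverse limits of trees with symmetric legs. The difficulty is to make the limit chainable. For this, all translates of the path traced by one leg have to follow a single path. We achieve this for an arbitrary finite group by starting from a self-similar loop.

A map $[0,1]\to[0,1]$ is {\em pinned} if it is continuous and fixes $0$ and $1$. Two subsets of a metric space are {\em $\epsilon$-nested} if one lies in the closed $\epsilon$-neighborhood of the other. A path is {\em $\epsilon$-crooked} if the images of any two intersecting closed intervals are $\epsilon$-nested.

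Pinned $\epsilon$-crooked maps exist for all $\epsilon>0$. Indeed, Bing's crooked patterns \cite{B1} give a pinned $\kappa$ such that for all $a<b$ there are $a\leq b'\leq a'\leq b$ with $|\kappa(a')-\kappa(a)|\leq\epsilon$ and $|\kappa(b')-\kappa(b)|\leq\epsilon$. Suppose that $A$ and $B$ are intersecting intervals, and that $a\in A$ and $b\in B$ have images at distance greater than $\epsilon$ from $\kappa(B)$ and $\kappa(A)$, respectively. Say $a<b$. Then $b'\notin A$, so $b'\in B$, and so $a'\in B$, a contradiction.

For a finite group $G$, consider the {\em star}
\[
S(G)=\{t\mathbf{1}_\gamma\colon \gamma\in G,\ 0\leq t\leq1\}\subseteq\ell^1(G),
\]
where the $\mathbf 1_\gamma$ are the basis vectors. The group $G$ acts on it isometrically by left translations, and this action commutes with multiplication by scalars from $[0,1]$. A {\em loop} is a continuous map $[0,1]\to S(G)$ that sends both end points to $0$.

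\begin{proposition}\label{loops}
Let $G$ be a finite group, let $S=S(G)$, and let $0<\epsilon<1$. There are loops $v,w$ and pinned maps $\psi_\gamma$, $\gamma\in G$, such that:
\begin{enumerate}
\item $\|\gamma w(s)-v(\psi_\gamma(s))\|\leq\epsilon$ for all $\gamma$ and $s$;
\item $w$ is onto $S$;
\item if a closed interval $J\subseteq[0,1]$ contains $0$ or $1$, then $d_H(v(J),rS)\leq\epsilon$ for some $r\in[0,1]$;
\item $v$ is $\epsilon$-crooked.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof that Proposition \ref{loops} implies Proposition \ref{exist}]
Let $\n=\{N_1\supsetneq\dots\supsetneq N_k\}$. Fix open normal subgroups $M_1\supseteq M_2\supseteq\cdots$ of $\Gamma$ with trivial intersection. Let $T_n$ be the finite tree obtained from $\Gamma\times[0,k]$ by collapsing $\Gamma\times\{0\}$ to a root, and by identifying $(\gamma,t)$ with $(\gamma',t)$ whenever $i-1<t\leq i$ and $\gamma^{-1}\gamma'\in N_iM_n$. The group $\Gamma$ acts on $T_n$ by left translations.

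Let $T_n^i$ be the set of points $[\gamma,t]$ with $t\leq i$. For $i\geq 1$ it is fixed pointwise by $N_iM_n$. Let $S_n=S(\Gamma/M_n)$, and define $\theta_n\colon S_n\to T_n$ by $\theta_n(t\mathbf 1_{\gamma M_n})=[\gamma,kt]$. This map is continuous and equivariant, and it sends $\frac ikS_n$ onto $T_n^i$.

Fix metrics on the trees. We define maps $f_n\colon T_{n+1}\to T_n$ by recursion. Given $f_1,\ldots,f_{n-1}$, put $\theta_{m,n}=f_m\cdots f_{n-1}\theta_n$ for $m\leq n$. Choose $\epsilon$ so small that each $\theta_{m,n}$ sends points at distance at most $3\epsilon$ to points at distance at most $1/n$. Apply Proposition \ref{loops} to $\Gamma/M_n$ and $\epsilon$, and let
\[
f_n[\gamma,i-1+s]=\theta_n\big(\tfrac ik\,\gamma w(s)\big),\qquad 1\leq i\leq k,\ 0\leq s\leq1.
\]
This is well defined and continuous, because $w$ is a loop and $N_iM_{n+1}$ fixes $T_n^i$ pointwise. The map $f_n$ is equivariant, and $f_n(T_{n+1}^i)=T_n^i$ by (2).

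Define a path $\hat v\colon[0,k]\to S_n$ by $\hat v(i-1+s)=\frac ikv(s)$.

\smallskip
\noindent{\bf Claim.} The path $\hat v$ is $3\epsilon$-crooked.

\begin{proof}[Proof of the Claim]
The sets $rS_n$ are nested. So by (3), the image of a closed interval that contains an integer is within Hausdorff distance $\epsilon$ of one of them. Let $A$ and $B$ be intersecting closed intervals. If both contain an integer, their images are $2\epsilon$-nested. If neither does, apply (4).

Suppose that $A$ contains an integer and $B\subseteq(i-1,i)$. Then $A'=A\cap[i-1,i]$ contains an integer and meets $B$. By (4), either $\hat v(B)$ lies in the $\epsilon$-neighborhood of $\hat v(A')$, and we are done, or $d_H(\hat v(B),\hat v(A'\cup B))\leq\epsilon$. In the latter case $\hat v(B)$ is within $2\epsilon$ of some $rS_n$, so $\hat v(A)$ and $\hat v(B)$ are $3\epsilon$-nested.
\end{proof}

Choose one representative $\gamma$ for each edge of $T_{n+1}$, and put
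\[
\chi_n[\gamma,i-1+s]=i-1+\psi_{\gamma M_n}(s).
\]
The maps $\psi_{\gamma M_n}$ are pinned, so $\chi_n\colon T_{n+1}\to[0,k]$ is continuous. Put $c_{m,n}=\theta_{m,n}\hat v$. By the Claim, this path is $1/n$-crooked.

Let $Y$ be the inverse limit of $\{T_n,f_n\}$, with projections $\pr_n$ and the coordinatewise action of $\Gamma$. It is a nondegenerate continuum. Let $p_n=\chi_n\pr_{n+1}\colon Y\to[0,k]$. By (1),
\begin{equation}\label{factor}
d\big(\pr_m(y),c_{m,n}(p_n(y))\big)\leq1/n\qquad\text{for }y\in Y,\ m\leq n.
\end{equation}
Hence the largest diameter of a fiber of $p_n$ tends to $0$, and $Y$ is chainable.

Let $K,L\subseteq Y$ be intersecting continua. Then $p_n(K)$ and $p_n(L)$ are intersecting intervals. By \eqref{factor}, $\pr_m(K)$ and $\pr_m(L)$ are $3/n$-nested for all $n\geq m$, so they are nested. The same inclusion holds for infinitely many $m$, so $K$ and $L$ are nested. Thus $Y$ is a pseudo-arc.

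Finally, let $F_i$ be the inverse limit of the trees $T_n^i$. Since $\pr_n(F_i)=T_n^i$, these continua form a flag. The group $\Gamma$ fixes $F_0$, and $N_i$ fixes $F_i$ pointwise. If $y\notin F_{i-1}$, then $\pr_n(y)\notin T_n^{i-1}$ for all large $n$. The stabilizer of $y$ is then contained in $\bigcap_nN_iM_n=N_i$. So the action belongs to $X(F,\n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loops}]
Let $\eta=\epsilon/4$. All maps below are continuous, and norms of maps are supremum norms.

\smallskip
\noindent{\bf Claim 1.} There are a loop $u$ onto $S$ and affine maps $\lambda_\gamma\colon[0,1]\to[0,1]$ such that $u\lambda_\gamma=(1-\eta)\gamma u$ for all $\gamma\in G$.

\begin{proof}
Divide $[0,1]$ into $|G|+1$ equal intervals, and fix a loop $u_0$ onto $S$. To a loop $u$ assign the loop that runs through $u_0$ on the first interval and through the loops $(1-\eta)\gamma u$, $\gamma\in G$, on the others. This is a contraction of the complete metric space of loops. Take its fixed point.
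\end{proof}

\noindent{\bf Claim 2.} There are surjections $a$ and $b_\gamma$, $\gamma\in G$, of $[0,1]$ onto itself such that $\|\gamma ua-ub_\gamma\|\leq2\eta$ for all $\gamma$.

\begin{proof}
Fix $\gamma$. By Claim 1, we have $\|\gamma u(x)-u(y)\|\leq\eta$ for all points $(x,y)$ of the two segments
\[
\{(t,\lambda_\gamma(t))\colon t\in[0,1]\}\qquad\text{and}\qquad\{(\lambda_{\gamma^{-1}}(t),t)\colon t\in[0,1]\}.
\]
The segments intersect, because $\lambda_{\gamma^{-1}}\lambda_\gamma$ has a fixed point. Let $(a'_\gamma,b'_\gamma)$ be a path onto their union. Both coordinates are onto $[0,1]$, and $\|\gamma ua'_\gamma-ub'_\gamma\|\leq\eta$.

Start with $a=\id$ and treat the elements $\gamma$ one at a time. By Lemma \ref{climb}(2), there are surjections $\rho,\rho'$ with $\|ua\rho-ua'_\gamma\rho'\|\leq\eta$. Precompose $a$ and all previously defined $b_{\gamma'}$ with $\rho$, and put $b_\gamma=b'_\gamma\rho'$. Precomposition preserves the earlier estimates.
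\end{proof}

\noindent{\bf Claim 3.} There are $v$, $w$, and $\psi_\gamma$ that satisfy (2) and (3), and satisfy (1) with $3\eta$ in place of $\epsilon$.

\begin{proof}
Fix $m\geq12/\eta$ and let $J_j=[j/m,(j+1)/m]$. Let $z\colon[0,1]\to[0,1]$ be affine on each $J_j$, with $z(j/m)=0$ for even $j$ and $z(j/m)=1$ for odd $j$. Let $\mu(s)=\min\{3s,1,3-3s\}$, and put
\[
v(s)=\mu(s)\,u(z(s)),\qquad w(s)=\mu(s)\,u(a(z(s))).
\]
Since $\mu=1$ on some $J_j$, condition (2) holds.

For (3), let $r=\max_J\mu$, so that $0\in v(J)\subseteq rS$. If $J$ is shorter than $1/m$, then $r\leq3/m$. Otherwise $J$ contains some $J_j$ on which $\mu\geq r-6/m$, and $uz$ maps $J_j$ onto $S$. In both cases $d_H(v(J),rS)\leq6/m$.

Fix $\gamma$. The map $f=b_\gamma z$ sends each $J_j$ onto $[0,1]$. For $0\leq j\leq m-2$, choose $s_j\in J_j$ with $f(s_j)=z(j/m)$. Then $s_0<s_1<\dots<s_{m-2}<1$. Let $\psi_\gamma$ be $0$ on $[0,s_0]$, let
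\[
\psi_\gamma=(z\restriction J_j)^{-1}\circ f\qquad\text{on }[s_j,s_{j+1}],\quad 0\leq j\leq m-3,
\]
and let $\psi_\gamma$ increase affinely from $(m-2)/m$ to $1$ on $[s_{m-2},1]$. The pieces agree at $s_j$, where the value is $j/m$. So $\psi_\gamma$ is pinned, and $|\psi_\gamma(s)-s|\leq2/m$ for all $s$.

On $[s_0,s_{m-2}]$ we have $z\psi_\gamma=b_\gamma z$, so Claim 2 gives
\[
\|\gamma w(s)-v(\psi_\gamma(s))\|\leq2\eta+|\mu(s)-\mu(\psi_\gamma(s))|\leq2\eta+6/m\leq3\eta.
\]
For the remaining $s$, both $\gamma w(s)$ and $v(\psi_\gamma(s))$ have norm at most $6/m$, so their distance is at most $\eta$.
\end{proof}

It remains to obtain (4). By uniform continuity of $v$, there is a pinned $\kappa$ such that $v\kappa$ is $\epsilon$-crooked. The loop $v\kappa$ still satisfies (3). We again treat the elements $\gamma$ one at a time. By Lemma \ref{climb}(2), there are pinned $\rho,\rho'$ with $\|v\psi_\gamma\rho-v\kappa\rho'\|\leq\eta$. Precompose $w$ and all $\psi_{\gamma'}$, $\gamma'\neq\gamma$, with $\rho$, and replace $\psi_\gamma$ by $\rho'$. At the end $w$ is still onto, and $\|\gamma w-v\kappa\psi_\gamma\|\leq4\eta=\epsilon$ for all $\gamma$. Thus $v\kappa$, $w$, and the $\psi_\gamma$ are as required.
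\end{proof}

\section{Open dense orbit in $\aut\acts I(\p)$}

In this section we prove Theorem \ref{pre}. Call a closed set $M\subseteq\p$ {\em linked} if $\pi(M)$ is a continuum. Epimorphisms send linked sets to intervals, and Hausdorff limits of linked sets are linked. A {\em neighbor} of $M$ is a point of $\pi^{-1}(\pi(M))\setminus M$.

\begin{lemma}\label{neigh}
A linked set $M$ has at most two neighbors. If it has two, $y$ and $z$, then every linked set $M'$ with $\pi(y),\pi(z)\in\pi(M')$ contains $M$.
\end{lemma}

\begin{proof}
Given finitely many neighbors, any epimorphism $q$ with small enough fibers sends them to distinct vertices that lie outside the interval $q(M)$ and are adjacent to it. There are at most two such vertices, one on each side. In the second statement, the interval $q(M')$ comes within one step of both $q(y)$ and $q(z)$, so it contains $q(M)$. As the fibers of $q$ can be arbitrarily small, $M\subseteq M'$.
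\end{proof}

Let $x\in P$ and let $\phi\colon\p\to A$ be an epimorphism. As $K$ ranges over the continua containing $x$, the sets $\phi[K]=\phi(\pi^{-1}K)$ form a chain of intervals
\[
\phi(\pi^{-1}x)=A_0\subsetneq A_1\subsetneq\dots\subsetneq A_n=A.
\]
We call it the {\em type} of $x$ with respect to $\phi$. The idea of attaching such chains to points is taken from the approach of Solecki and Tsankov to the homogeneity of the pseudo-arc. The $i$th {\em layer} $H_i$ is the closure of the union of all $\pi^{-1}K$ with $x\in K$ and $\phi[K]\subseteq A_i$. The layers are linked and increasing, $\phi(H_i)=A_i$, and $H_n=\p$. By Lemma \ref{struct}(1), they are invariant under any compact subgroup of $\aut$ that fixes $x$. Note that such subgroups are profinite.

\begin{lemma}\label{layer}
For $i<n$, each vertex of $A_{i+1}\setminus A_i$ is the image of a neighbor of $H_i$ that belongs to $H_{i+1}$.
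\end{lemma}

\begin{proof}
Let $K'$ be the intersection of all continua $K\ni x$ with $\phi[K]\supseteq A_{i+1}$. They are nested, so $K'$ is a continuum, and $\phi[K']=A_{i+1}$ by compactness. Also $\pi(H_i)\subseteq K'$. Every continuum containing $x$ either lies in $\pi(H_i)$ or contains $K'$. Between two distinct nested continua there is always a third one, so $\pi(H_i)=K'$. The lemma follows, since $\pi^{-1}K'\subseteq H_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pre}(2)]
Let $\Gamma\leq\aut$ be compact, and let $x\in P$ be fixed by $\Gamma$. Take an epimorphism $\phi\colon\p\to A$ with $|A|\geq3$, so that $n\geq1$. By Lemma \ref{layer}, the invariant layer $H_{n-1}$ has a neighbor $y$ with $\phi(y)\notin A_{n-1}$. By Lemma \ref{neigh}, the stabilizer of $y$ has index at most two in $\Gamma$. Its fixed set in $P$ is a continuum $K$ containing $x$ and $\pi(y)$, so $\phi[K]=A$.

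Thus for every $\delta>0$ some subgroup of index at most two has a $\delta$-dense fixed set. Among any three elements of $\Gamma$ there are two, $\gamma$ and $\gamma'$, such that $\gamma^{-1}\gamma'$ belongs to this subgroup for arbitrarily small $\delta$. Hence $\gamma=\gamma'$.
\end{proof}

Let $I_0$ be the set of $\sigma\in I(\p)$ that have no fixed point in $\p$. By compactness, $I_0$ is open in $I(\p)$. By \cite[Proposition 2.6, Lemmas 2.10 and 3.4]{K}, each nonempty open subset of $I(\p)$ contains some $\sigma$ that admits an epimorphism $\phi\colon\p\to[2n]$ with $\phi\sigma=2n+1-\phi$. Hence $I_0$ is dense. We have to show that it is one orbit.

Each $\sigma\in I_0$ has exactly one fixed point $x_\sigma$ in $P$. Indeed, choose a clopen $D\subseteq\p$ whose complement is $\sigma D$. The fixed set of $\sigma$ in $P$ is a continuum by (P3), and it is the homeomorphic image under $\pi$ of a closed subset of $D$. So it is a point. Its fiber has the form $\{e,\sigma e\}$. The main step is to move this pair.

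\begin{proposition}\label{move}
Let $\sigma\in I_0$, let $e\in\pi^{-1}x_\sigma$, and let $\phi\colon\p\to A$ be an epimorphism. There is a neighborhood $U$ of $\sigma$ in $I_0$, equal to $I_0$ if $|A|=1$, with the following property. For every $\tau\in U$ and every epimorphism $q\colon\p\to B$ refining $\phi$, there are $e'\in\pi^{-1}x_\tau$ and $g\in V_\phi$ such that
\[
q(ge)=q(e')\qquad\text{and}\qquad q(g\sigma e)=q(\tau e').
\]
\end{proposition}

\begin{proof}[Proof that Proposition \ref{move} implies Theorem \ref{pre}(1)]
Fix $\sigma\in I_0$ and an epimorphism $\phi_0$. Choose an epimorphism $\phi$ that refines $\phi_0$ and $\phi_0\sigma$. Take $U$ from Proposition \ref{move}, and shrink it so that $\phi_0\tau=\phi_0\sigma$ for all $\tau\in U$. If $\phi_0$ is constant, we take $\phi$ constant and $U=I_0$. We show that every $\tau\in U$ is a limit of $V_{\phi_0}$-conjugates of $\sigma$. By Lemma \ref{baire}, this will finish the proof.

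Let $q_0\colon\p\to B_0$ be an epimorphism refining $\phi_0$. Apply Proposition \ref{move} to some $q$ that refines $\phi$, $q_0$, and $q_0\tau$. Put $\sigma_1=g\sigma g^{-1}$. Since $g\in V_\phi$, we have $\phi_0\sigma_1=\phi_0\sigma=\phi_0\tau$, so
\begin{equation}\label{over}
\phi_0\tau\sigma_1=\phi_0.
\end{equation}
The maps $q_0$ and $q_0\tau\sigma_1$ agree on the fiber $\{ge,g\sigma e\}$ of $x_{\sigma_1}$, because
\begin{align*}
q_0\tau\sigma_1(ge)&=q_0\tau(g\sigma e)=q_0\tau(\tau e')=q_0(ge),\\
q_0\tau\sigma_1(g\sigma e)&=q_0\tau(ge)=q_0\tau(e')=q_0(g\sigma e).
\end{align*}

Take a composant of $P$ that misses $x_{\sigma_1}$. Its preimage is dense in $\p$: the closure omits at most two points by Lemma \ref{neigh}, and $\p$ has no isolated points. So there is a continuum $L\not\ni x_{\sigma_1}$ with $q_0(\pi^{-1}L)=B_0$. Choose a $\sigma_1$-invariant open neighborhood $O$ of $x_{\sigma_1}$ that misses $L$ and is so small that $q_0=q_0\tau\sigma_1$ on $\pi^{-1}\overline O$.

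By Lemma \ref{slice}, with $H$ trivial, $P\setminus O$ is covered by finitely many sets $S\cup\sigma_1S$, where $S$ is relatively clopen and disjoint from $\sigma_1S$, and the first $S$ contains $L$. Removing from each $S$ the earlier sets of the cover, we get a closed set $E\supseteq L$ such that $P\setminus O$ is the disjoint union of $E$ and $\sigma_1E$. Define
\[
\xi=\begin{cases}
q_0&\text{on }\pi^{-1}(\overline O\cup E),\\
q_0\tau\sigma_1&\text{on }\pi^{-1}(\overline O\cup\sigma_1E).
\end{cases}
\]
These two closed sets cover $\p$, every edge lies in one of them, and the formulas agree on their intersection. The map $\xi$ is onto $B_0$ since $L\subseteq E$. So $\xi$ is an epimorphism, and (L2) gives $h\in\aut$ with $q_0h=\xi$. By \eqref{over}, $h\in V_{\phi_0}$.

For every $y\in\p$ there is $z\in\p$ with
\[
q_0(hy)=q_0(z)\qquad\text{and}\qquad q_0(h\sigma_1y)=q_0(\tau z).
\]
Indeed, take $z=y$ on the first set and $z=\tau\sigma_1y$ on the second. Since $\tau$ is uniformly continuous, $h\sigma_1h^{-1}=(hg)\sigma(hg)^{-1}$ is as close to $\tau$ as we wish once the fibers of $q_0$ are small enough.
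\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Let $\mathcal T$ be the set of all intervals $\phi(M)$, where $M$ is linked and $x_\sigma\in\pi(M)$.

\smallskip
\noindent{\bf Claim 1.} If $\tau\in I_0$ is close enough to $\sigma$, then:
\begin{enumerate}
\item[(a)] some $e'\in\pi^{-1}x_\tau$ satisfies $\phi(e')=\phi(e)$ and $\phi(\tau e')=\phi(\sigma e)$;
\item[(b)] each interval in the type of $x_\tau$ with respect to $\phi$ is comparable under inclusion with each member of $\mathcal T$.
\end{enumerate}

\begin{proof}
If $\tau_m\to\sigma$, then the fibers $\pi^{-1}x_{\tau_m}$ can accumulate only at $e$ and $\sigma e$. As $\tau_m$ interchanges the two points of its fiber, (a) follows.

Suppose that (b) fails for a sequence $\tau_m\to\sigma$. Passing to a subsequence, we have one interval $A'\neq A$ that belongs to the types of all $x_{\tau_m}$ and is incomparable with a fixed $\phi(M)\in\mathcal T$. The corresponding layer is $\tau_m$-invariant, and by Lemma \ref{layer} it has a neighbor $y_m$ with $\phi(y_m)\notin A'$. We may assume that these layers converge to a set $H$ and that $y_m\to y$.

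Then $H$ is linked and $\sigma$-invariant, $\phi(H)=A'$, $\pi(y)\in\pi(H)$, and $\phi(y)\notin A'$. So the neighbors of $H$ are the two distinct points $y$ and $\sigma y$. Both $\pi(H)$ and $\pi(M)$ contain $x_\sigma$, so they are nested and $\sigma$-invariant. If $\pi(y)\in\pi(M)$, then also $\pi(\sigma y)\in\pi(M)$, and $H\subseteq M$ by Lemma \ref{neigh}. Otherwise $\pi(M)\subseteq\pi(H)$ and $M$ contains neither $y$ nor $\sigma y$, so $M\subseteq H$. In both cases $A'$ is comparable with $\phi(M)$, a contradiction.
\end{proof}

Let $U$ be a neighborhood of $\sigma$ on which (a) and (b) hold. If $|A|=1$, they hold on all of $I_0$.

\smallskip
\noindent{\bf Claim 2.} There are epimorphisms $c\colon\p\to C$ and $\chi\colon C\to A$ with $\chi c=\phi$ such that $c(e)\neq c(\sigma e)$, the graph $C$ contains two disjoint intervals that $\chi$ maps onto $A$, and $\chi(J)\in\mathcal T$ for every interval $J$ containing $c(e)$ or $c(\sigma e)$.

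\begin{proof}
By (L3), the second condition holds for some $c$, and it passes to refinements. So the first two conditions hold whenever the fibers of $c$ are small enough. Suppose that the third fails for a sequence $c_m$ with fiber diameters tending to $0$, as witnessed by intervals $J_m$. Pass to a subsequence along which $c_m^{-1}(J_m)$ converges to a set $M$. Any two points of $\pi(c_m^{-1}(J_m))$ are joined in this set by a finite sequence with steps tending uniformly to $0$, so $M$ is linked. It contains $e$ or $\sigma e$, and $\chi_m(J_m)=\phi(M)$ for large $m$. This is a contradiction.
\end{proof}

Deleting the edge between $c(e)$ and $c(\sigma e)$ splits $C$ into two {\em halves}. We view them as walks that start at $c(e)$ and at $c(\sigma e)$ (see Appendix A for the terminology). At least one half is mapped by $\chi$ onto $A$.

Fix $\tau\in U$ and $e'$ as in (a), and write $\phi=\psi q$. Let $A_0\subsetneq\dots\subsetneq A_n$ be the type of $x_\tau$, let $H_i$ be its layers, and let $B_i=q(H_i)$. The $B_i$ are increasing intervals that contain $q(e')$ and $q(\tau e')$, with $\psi(B_i)=A_i$ and $B_n=B$. By Lemma \ref{layer}, each vertex of $A_{i+1}\setminus A_i$ is the image of a vertex of $B_{i+1}$ adjacent to $B_i$.

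Let $a$ be the walk in $A$ obtained by applying $\chi$ to the half that starts at $c(e)$. By Claim 2 and (b), the range of each initial segment of $a$ is comparable with each $A_i$. So $a$ visits all of $A_i$ before it leaves $A_i$.

We construct a walk $b$ in $B$ such that $\psi b$ discovers the same vertices as $a$, in the same order. Start at $q(e')$, step to $q(\tau e')$, and traverse $B_0$. Having traversed $B_i$, move through $B_i$ to visit the adjacent vertices that lie over $A_{i+1}\setminus A_i$, in the order prescribed by $a$, and then traverse $B_{i+1}$. If $a$ is not onto $A$, stop as soon as its range has been discovered. Otherwise continue until all of $B$ has been traversed.

By Lemma \ref{pointed}, applied to $a$ and $\psi b$, there is a walk in
\[
\{(s,t)\in C\times B\colon\chi(s)=\psi(t)\}
\]
that starts at $(c(e),q(e'))$ and whose coordinates range exactly over the first half and over the range of $b$. In the same way, the second half yields a walk that starts at $(c(\sigma e),q(\tau e'))$.

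Join the domains of these two walks by an edge between their initial vertices. We obtain $D\in\g$ and epimorphisms $\rho_C\colon D\to C$ and $\rho_B\colon D\to B$ with $\chi\rho_C=\psi\rho_B$. The new edge is the only edge of $D$ over the edge between $c(e)$ and $c(\sigma e)$. By (L3), there is an epimorphism $f\colon\p\to D$ with $\rho_Cf=c$, and it must send $e$ and $\sigma e$ to the two initial vertices. By (L2), there is $g\in\aut$ with $qg=\rho_Bf$. Then $q(ge)=q(e')$ and $q(g\sigma e)=q(\tau e')$, and $\phi g=\psi\rho_Bf=\chi c=\phi$.
\end{proof}

\appendix
\section{}

We collect here some elementary tools. The first is a form of the standard criterion for non-meager orbits; compare \cite[Proposition 3.2]{KR}.

\begin{lemma}\label{baire}
Let a Polish group $G$ act continuously on a nonempty Polish space $X$. Suppose that every orbit is dense, and that $V\cdot x$ is somewhere dense for every $x\in X$ and every neighborhood $V$ of the identity. Then the action is transitive.
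\end{lemma}

\begin{proof}
Suppose that $G\cdot x$ is covered by closed nowhere dense sets $E_n$. By the Baire category theorem, some $\{g\colon g\cdot x\in E_n\}$ contains a set $g_0V$, where $V$ is a neighborhood of the identity. Then $V\cdot x\subseteq g_0^{-1}E_n$ is nowhere dense, a contradiction.

So each orbit is non-meager. Being analytic, it is comeager in a nonempty open set $U$, and hence in $G\cdot U$, which is dense. Thus every orbit is comeager, and there is only one.
\end{proof}

A {\em walk} in a graph is an edge-preserving map to it from some $[m]\in\g$. In a product of two members of $\g$, a step may change each coordinate by at most one. For walks $a\colon[m]\to A$ and $b\colon[l]\to A$, where $A\in\g$, let
\[
Z(a,b)=\{(i,j)\in[m]\times[l]\colon a(i)=b(j)\}.
\]
The next lemma is the classical mountain climbing lemma. The use of the chessboard theorem for statements of this kind is due to Solecki; see \cite{K}.

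\begin{lemma}\label{climb}
\begin{enumerate}
\item If $a$ and $b$ are walks in $[n]$ from $1$ to $n$, then $Z(a,b)$ contains a walk from $(1,1)$ to $(m,l)$.
\item If $f,f'\colon[0,1]\to[0,1]$ are continuous surjections and $\delta>0$, then there are continuous surjections $\rho,\rho'\colon[0,1]\to[0,1]$ with $|f\rho-f'\rho'|\leq\delta$. If $f$ and $f'$ are pinned, then $\rho$ and $\rho'$ can be chosen pinned.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, by Steinhaus' chessboard theorem, a path that avoids $Z(a,b)$ and changes one coordinate at a time joins $\{i=1\}\cup\{j=l\}$ to $\{i=m\}\cup\{j=1\}$. Along it, $a(i)-b(j)$ goes from a nonpositive to a nonnegative value in steps of size at most one. So it vanishes somewhere, a contradiction.

(2) In the pinned case, sample $f$ and $f'$ on a fine grid, round the values to a fine grid so as to obtain walks, apply (1), and interpolate linearly. In general, first precompose each map with a continuous surjection that starts at a preimage of $0$ and ends at a preimage of $1$.
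\end{proof}

A walk {\em discovers} a vertex when it visits that vertex for the first time.

\begin{lemma}\label{pointed}
Suppose that walks $a$ and $b$ in $A\in\g$ discover the same vertices in the same order. Then $Z(a,b)$ contains a walk that starts at $(1,1)$ and projects onto both $[m]$ and $[l]$.
\end{lemma}

\begin{proof}
Let $J$ be the common range. We first note that all pairs in $Z(a,b)$ lying over the end vertices of $J$ belong to one component $Z_0$, and that $Z_0$ projects onto both factors. This is clear if $|J|=1$. Otherwise, Lemma \ref{climb}(1) joins each pair over $\min J$ to each pair over $\max J$. For the projections, apply it after precomposing $a$ and $b$ with surjective walks that start over $\min J$ and end over $\max J$.

It remains to show that $(1,1)\in Z_0$, which we do by induction on $|J|$. Let $|J|>1$, and let $i$ and $j$ be the times at which $a$ and $b$ discover their last vertex. This vertex is an end of $J$, so $(i,j)\in Z_0$. The pair $(i-1,j-1)$ lies over an end of the common range of $a\restriction[i-1]$ and $b\restriction[j-1]$. By the induction hypothesis, it is joined to $(1,1)$.
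\end{proof}

\end{document}
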